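\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{conje}{Conjecture E}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Obb}{\mathbb{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
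\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Gc}{\check{G}}
\newcommand{\Tc}{\check{T}}
\newcommand{\Bc}{\check{B}}
\newcommand{\Vt}{\widetilde{V}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\pt}{\tilde{\phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PGL}{\mathrm{PGL}}

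\begin{document}
\title[Galois periods at the Iwahori level]{Galois periods at the Iwahori level, base change and Prasad's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be an unramified quadratic extension of non-Archimedean local fields and let $G$ be a quasi-split reductive group over $F$ which splits over $E$. We first determine the Iwahori invariants of the Schwartz space of $G(E)/G(F)$, and of its pure inner forms, as a module over the affine Hecke algebra. We then identify this module, at each central character, with the equivariant homology of a fiber product attached to base change on the dual side. We deduce the space of Galois periods, and all higher Ext groups, of every Iwahori-spherical standard representation of $G(E)$. This settles Prasad's conjecture for the Iwahori-spherical representations of these groups, in all types. His multiplicity formula holds when the centralizer of the parameter is finite or connected. It fails in general, already for $\SU_4$, and we prove a corrected formula.
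\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The purpose of this article is to compute Galois periods at the Iwahori level in terms of the Langlands dual group. The work has two parts. In the first we determine the Iwahori invariants of the Schwartz space of a Galois symmetric space as a module over the affine Hecke algebra. In the second we attach a module to quadratic base change by a construction on the dual side, prove that the two modules agree, and read off the periods.

\medskip
Let $E/F$ be a quadratic extension of non-Archimedean local fields and $G$ a quasi-split reductive group over $F$. The group $G(E)$ acts on
$$X=\{x\in G(E)\mid x\bar x=1\}$$
by $g\cdot x=gx\bar g^{-1}$, and the stabilizer of $x$ is $G_x(F)$ for a pure inner form $G_x$ of $G$. Prasad \cite{Pr} defines a quadratic character $\omega$ of each $G_x(F)$ and a quasi-split group $G^{op}$ with $G^{op}(E)=G(E)$. For a Langlands parameter $\psi$, write $Z_\psi$ for its centralizer in $\Gc$ and put $A_\psi=\pi_0(Z_\psi)$.

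Let $\pi$ be an irreducible representation of $G(E)$ with parameter $(\phi,\tau)$, where $\tau\in\mathrm{Irr}(A_\phi)$. Prasad predicts that $\pi$ has a $(G_x(F),\omega)$-equivariant linear form only if $\phi$ extends to a parameter $\pt$ of $G^{op}$ over $F$, and that the converse holds for the generic member of the packet. For $\pi$ in a generic packet he conjectures that
\begin{equation}\label{prasad}
\sum_{x\in G(E)\backslash X}\dim\Hom_{G_x(F)}(\pi,\omega)=\sum_{\pt}\dim\big(\tau^{A_{\pt}}\big)\,\frac{\deg(\pt)}{d_0(\pt)};
\end{equation}
see \cite[Conjecture 2]{Pr}, which we quote in the form given in \cite{Lu}. Here $\pt$ runs over the conjugacy classes of extensions of $\phi$, the integer $\deg(\pt)$ is the local degree of the base change map at $\pt$, and $d_0(\pt)$ is the index of the image of $A_{\pt}$ in $A_\phi^{\Gal(E/F)}$.

\medskip
The multiplicities of generic representations are known for $\GL_n$ \cite{Ma} and for unitary groups \cite{FLO}, \cite{BP2}. The conjecture has also been studied for $\SL_n$ \cite{AP}, for $\mathrm{GSp}_4$ \cite{Lu}, for regular supercuspidal representations \cite{Zh}, and for cuspidally induced representations of classical groups \cite{MO}. For a general group, Beuzart-Plessis \cite{BP1} computed the multiplicity of the Steinberg representation, extending \cite{BC}, and compared the multiplicities of stable discrete series on inner forms. The analogous problem over a finite field was solved by Lusztig \cite{L}. We refer to \cite{BP3} for a recent account. We know of no published formula for the remaining Iwahori-spherical discrete series of a general group.

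\medskip
Our method comes from the work of Farang-Hariri \cite{FH} on the theta correspondence. To a morphism of dual groups she attaches a fiber product $\cX$ with the Springer resolution. She filters its $K$-theory by nilpotent orbits, and proposes this $K$-theory as a model for the Iwahori invariants of a Schwartz space. For the pair $(\GL_1,\GL_m)$ she compares the two modules through the polynomial representation. We apply the same plan to the base change map of $G^{op}$. Models of this kind are also expected in relative Langlands duality \cite{BZSV}, and Shtotland \cite{Sh} has obtained one for $\GL_{2n}/\mathrm{Sp}_{2n}$.

\medskip
From now on $E/F$ is unramified and $G$ splits over $E$. There is no condition on the type of $G$, on its center, or on the characteristic. Let $I$ be an Iwahori subgroup of $G(E)$ and $\cH$ its Hecke algebra. The character $\omega$ extends to $G(E)$, and the object we study is the $\cH$-module $M=(\cS(X)\otimes\omega)^I$. Write ${}^LG^{op}=\Gc\rtimes\langle\theta\rangle$, and let $\cP$ be the ring of $\Tc$-invariant functions on the coset $\Tc\theta$.

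In \S\ref{sec3} we describe the $I$-orbits on $X$ and the action of $\cH$. In \S\ref{sec4} we define a module $\cU$ by extending scalars in the polynomial representation, and we prove the following.

\begin{thma}[Theorem \ref{lattice}]
The module $M$ is isomorphic to the submodule of $\cU$ generated by the ideal of $\cP$ with generator $g\mapsto\det(1+g\,|\,\n)\det(q+g\,|\,\n)$.
\end{thma}

Here $q$ is the order of the residue field of $F$ and $\n$ is the nilradical of a Borel subalgebra of $\Lie\Gc$. In \S\ref{sec5} we pass to geometry. For $s\in\Tc$ with centralizer $L$, let $\cX$ be the variety of triples $(g,N,B)$, where $g\in\Gc\theta$ and $B$ is a Borel subgroup of $\Gc$, such that
$$g^2=s,\qquad \Ad(g)N=qN,\qquad s\in B,\qquad N\in\n_B.$$

\begin{thmb}[Theorem \ref{model}]
After completion at the central character $s$, the $\cH$-module $M$ is isomorphic to the equivariant Borel--Moore homology $H^L_*(\cX)$.
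\end{thmb}

Section \ref{sec6} contains the applications. For a parameter $\psi$ put $H_\psi=\C[\Lie Z_\psi]^{Z_\psi^0}$. If $\pt$ extends $\phi$, then $C_{\pt}=H_{\pt}\otimes_{H_\phi}\C$ is a finite-dimensional representation of $A_{\pt}$.

\begin{thmc}[Theorem \ref{main}]
For every Iwahori-spherical standard representation $\Pi(\phi,\tau)$ of $G(E)$,
\begin{equation}\label{corrected}
\sum_{x\in G(E)\backslash X}\dim\Hom_{G_x(F)}(\Pi(\phi,\tau),\omega)=\sum_{\pt}\dim\Hom_{A_{\pt}}(\tau,C_{\pt}).
\end{equation}
\end{thmc}

Theorem \ref{main} in fact computes $\Ext^i_{G_x(F)}(\Pi(\phi,\tau),\omega)$ for each $x$ and each $i$. In a generic packet the standard representations are irreducible, so the two formulas can be compared.

\begin{thmd}[Theorem \ref{consequences}]
The parameter of an irreducible Iwahori-spherical representation with a nonzero period extends to $G^{op}$, and the converse holds for the generic member of a generic packet. Formula \eqref{prasad} holds for the Iwahori-spherical members of a generic packet if $Z_\phi$ is finite or connected. It fails for a tempered representation of $\SL_4(E)$, with $G=\SU_4$.
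\end{thmd}

In particular \eqref{prasad} holds for all Iwahori-spherical discrete series when $G$ is semisimple. The failure in general has a simple cause: $A_{\pt}$ acts on $C_{\pt}$, and a numerical degree does not record this action.

We do not treat ramified extensions, nor representations without Iwahori-fixed vectors. The right hand side of \eqref{corrected} makes sense for them, which suggests the following.

\begin{conje}
Formula \eqref{corrected} holds for every quasi-split group, every quadratic extension and every member of a generic packet.
\end{conje}

\section{Notation}\label{sec2}

The field $F$ has uniformizer $\varpi$ and residue field $\mathbb F_q$, the extension $E/F$ is unramified and quadratic, and $Q=q^2$. Representations and homology have complex coefficients. Let $G$ be a connected reductive group over $\cO_F$ which splits over $\cO_E$, with a maximal torus $T$ contained in a Borel subgroup $B_G$. Let $\Lambda$ be the cocharacter lattice of $T$, which is the character lattice of $\Tc\subset\Gc$. Denote by $\Sigma\supset\Sigma^+\supset\Delta$ the roots, positive roots and simple roots of $\Gc$, and by $\check\alpha$ the root of $G$ corresponding to $\alpha\in\Sigma$. Put
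$$2\rho=\sum_{\alpha>0}\alpha,\qquad |\lambda|=\sum_{\alpha>0}\langle\lambda,\check\alpha\rangle .$$

Let $W$ be the Weyl group, $w_0$ its longest element and $\Wt=\Lambda\rtimes W$. Let $I\subset G(\cO_E)$ be the preimage of $B_G(\mathbb F_Q)$. The corresponding length function is
\begin{equation}\label{length}
\ell(\varpi^\lambda w)=\sum_{\alpha>0,\ w^{-1}\alpha>0}|\langle\lambda,\check\alpha\rangle|+\sum_{\alpha>0,\ w^{-1}\alpha<0}|\langle\lambda,\check\alpha\rangle+1| .
\end{equation}
The group $\Omega$ of elements of length zero is identified with $\Lambda/\Z\Sigma$, the character group of the center $Z(\Gc)$. For $g\in I\varpi^\lambda wI$, let $\kappa(g)\in\Omega$ be the class of $\lambda$ and put $\omega(g)=(-1)^{|\lambda|}$. Both maps are homomorphisms. Prasad's character is obtained from the half sum of the positive roots of $G$ and the quadratic character of $E/F$, which here is $(-1)^{\mathrm{val}}$. It is therefore the restriction of $\omega$ to $G_x(F)$.

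\medskip
Write $*$ for the action of the Galois involution on $\Lambda$ and $\Wt$. Let $\theta$ be the pinned involution of $\Gc$ which acts on $\Lambda$ by $\theta\lambda=-w_0\lambda^*$, so that ${}^LG^{op}=\Gc\rtimes\langle\theta\rangle$. The group $\langle\theta\rangle$ is always taken to have order two. Let $\Bc\supset\Tc$ be the Borel subgroup whose nilradical $\n$ is the sum of the \emph{negative} root spaces.

We use the following facts from \cite{St}. The group $W^\theta$ is generated by the longest elements $w_J$ attached to the $\theta$-orbits $J\subset\Delta$, and $w_J$ has a $\theta$-fixed representative in the Levi subgroup attached to $J$. Every semisimple element of $\Gc\theta$ is conjugate to an element of $\Tc\theta$. The torus $S=(\Tc^\theta)^0$ has centralizer $\Tc$, and it is a maximal torus of the centralizer of each element of $\Tc\theta$.

\medskip
The Hecke algebra $\cH$ of $(G(E),I)$ has the basis $T_w$, $w\in\Wt$, and parameter $Q$. We write $T_\alpha$ for $T_{s_\alpha}$, and $h^\vee(g)=h(g^{-1})$. The algebra $\cA=\C[\Lambda]$ embeds in $\cH$ by $e^\mu=q^{-|\mu|}T_{\varpi^\mu}$ for dominant $\mu$, and the center of $\cH$ is $\cZ=\cA^W$.

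The \emph{polynomial representation} is the module induced from the sign character of the finite Hecke algebra. It is faithful, its underlying space is $\cA$, and
\begin{equation}\label{poly}
T_\alpha+1=\frac{Q-e^{-\alpha}}{1-e^{-\alpha}}\,(1-\sigma_\alpha),
\end{equation}
where $\sigma_w$ is the natural action of $w\in W$ and $\sigma_\alpha=\sigma_{s_\alpha}$. Put $\delta=\prod_{\alpha\in\Sigma}(1-e^\alpha)(Q-e^\alpha)\in\cZ$. Then \eqref{poly} identifies $\cH[\delta^{-1}]$ with $\cA[\delta^{-1}]\rtimes W$.

\section{The Schwartz space at the Iwahori level}\label{sec3}

Let $\cS(X)$ be the space of locally constant compactly supported functions on $X$, and $M=(\cS(X)\otimes\omega)^I$. Call $w\in\Wt$ a \emph{twisted involution} if $w^*=w^{-1}$. The next lemma shows that $M$ is an affine version of the module of Lusztig and Vogan \cite{LV}.

\begin{lemma}\label{LV}
The $I$-orbits on $X$ are the sets $X\cap IwI$, where $w$ is a twisted involution. Let $a_w\in M$ be their characteristic functions.
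\begin{enumerate}
\item If $w'=uw(u^*)^{-1}$ has length $\ell(w)+2\ell(u)$, then $T_ua_w=\omega(u)a_{w'}$.
\item If $r$ is a simple affine reflection and $rw=wr^*>w$, then
$$(T_r+1)a_w=(q+1)(a_w+a_{rw}),\qquad (T_r+1)a_{rw}=(Q-q)(a_w+a_{rw}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $X$ meets $IwI$, then clearly $w^*=w^{-1}$. Conversely assume this. Let $\breve I$ be the Iwahori subgroup over the completed maximal unramified extension, with Frobenius $\mathrm{Fr}$. The set $X\cap IwI$ is the fixed locus of $x\mapsto \mathrm{Fr}(x)^{-1}$ on $\breve Iw\breve I$. The latter is homogeneous, with connected stabilizers, under the connected pro-algebraic group $\breve I\times\breve I$. The compatible Frobenius $(k,k')\mapsto(\mathrm{Fr}\,k',\mathrm{Fr}\,k)$ has fixed group $I$. By Lang's theorem, $X\cap IwI$ is a single $I$-orbit.

Let $rw>w$ and $P_r=I\cup IrI$. The function $(T_r+1)a_w$ is supported on $P_rwP_{r^*}$. Its value at a point $x$ of this set is the number of Frobenius-fixed pairs $(k,k')\in\breve P_r/\breve I\times\breve P_{r^*}/\breve I$ such that $k^{-1}xk'\in\breve Iw\breve I$.

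If $rw\ne wr^*$, then $\ell(rwr^*)=\ell(w)+2$ and there is exactly one such pair, necessarily fixed. Hence $(T_r+1)a_w=a_w+a_{rwr^*}$. Together with the obvious case $\ell(u)=0$, this gives (1) by induction on $\ell(u)$.

If $rw=wr^*$, the pairs form the graph of an isomorphism of projective lines, so $q+1$ of them are fixed. This is the first formula in (2). The second follows from $(T_r+1)^2=(Q+1)(T_r+1)$.
\end{proof}

Let $\cP=\C[\Lambda^\theta]$, with basis $\eps^\lambda$. We view it as the ring of $\Tc$-invariant functions on $\Tc\theta$ by $\eps^\lambda(t\theta)=\lambda(t)$. Pullback along $g\mapsto g^2$ is the finite $W^\theta$-equivariant homomorphism
$$j:\cA\longrightarrow\cP,\qquad j(e^\mu)=\eps^{\mu+\theta\mu}.$$

The element $\varpi^\lambda w_0$ is a twisted involution exactly when $\lambda\in\Lambda^\theta$. Fix $v\in\C$ with $v^2=-q$. For $\lambda\in\Lambda^\theta$ such that $\langle\lambda,\check\alpha\rangle\ge-1$ for all $\alpha>0$, put
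$$p_\lambda=v^{-|\lambda|}a_{\varpi^\lambda w_0}.$$
For these $\lambda$ we have $\ell(\varpi^\lambda w_0)=|\lambda|+\ell(w_0)$. Lemma \ref{LV}(1) then gives $e^\mu p_\lambda=p_{\lambda+\mu+\theta\mu}$ for dominant $\mu$. Since $e^\mu$ is invertible, this relation extends the definition of $p_\lambda$ to all $\lambda\in\Lambda^\theta$. We obtain an $\cA$-linear map
$$p:\cP\longrightarrow M,\qquad \eps^\lambda\longmapsto p_\lambda .$$
It is injective, because any finite set of weights can be translated into the dominant cone.

Put $Z^1=\{z\in Z(\Gc)\mid z\theta(z)=1\}$. For $x\in X$ let $\kappa_x$ be the restriction of $\kappa(x)$ to $Z^1$. It is a quadratic character, since $\kappa(x)\in\Omega^\theta$.

\begin{lemma}\label{generate}
We have $M=\cH\,p(\cP)$. Two points $x,x'\in X$ lie in the same $G(E)$-orbit if and only if $\kappa_x=\kappa_{x'}$.
\end{lemma}

\begin{proof}
Let $w$ be a twisted involution with $rw<w$. Then either $w'=rw=wr^*$ or $w'=rwr^*$ is a shorter twisted involution, and Lemma \ref{LV} shows that $\cH a_w=\cH a_{w'}$. Hence $\cH a_w$ depends only on the class of $w$ in $\Omega^\theta$. The unique minimal dominant weight $\lambda$ in such a class is fixed by $\theta$, so $\cH a_w=\cH p_\lambda$.

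It also follows that the $G(E)$-orbit of $x$ depends only on $\kappa(x)$. The action of $G(E)$ changes $\kappa(x)$ by an arbitrary element of $(1+\theta)\Omega$, and this subgroup is the annihilator of $Z^1$.
\end{proof}

We let $Z^1$ act on $M$ so that it acts by $\kappa_x$ on the summand $M_x$ of functions supported on the orbit of $x$. By the lemma, $M_x$ is the whole $\kappa_x$-eigenspace. The lemma also shows that the annihilator of $M$ in $\cZ$ is $\cZ\cap\ker j$. Thus $M$ is a module over the domain $\bar\cZ=j(\cZ)$.

\begin{proposition}\label{torsion}
The $\bar\cZ$-module $M$ is torsion free.
\end{proposition}

\begin{proof}
The stabilizers $G_x(F)$ are unimodular, so $X$ carries an invariant measure. It gives a nondegenerate bilinear form on $M$ with $\langle hm,m'\rangle=\langle m,h^\vee m'\rangle$. In particular $\cZ\cap\ker j$ is stable under $z\mapsto z^\vee$. For $m\in M$ consider the formal series
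$$\Xi(m)=\sum_{\lambda\in\Lambda^\theta}\langle m,p_\lambda\rangle\,\eps^{-\lambda}.$$
It satisfies $\Xi(zm)=j(z^\vee)\Xi(m)$ for $z\in\cZ$.

For $g\in G(\cO_E)\varpi^\nu G(\cO_E)$ with $\nu$ dominant, put $d(g)=\nu$. In the dominance order we have $d(gg')\le d(g)+d(g')$, and $d(\bar g^{-1})=\theta d(g)$. Suppose that $p_\lambda(x)\ne0$, and write $p_\lambda=e^{-\mu}p_{\lambda+\mu+\theta\mu}$ with $\mu$ very dominant. The function $e^{-\mu}$ is supported on elements $k^{-1}$ with $d(k)\le\mu$. For one such $k$ we get
$$\lambda+\mu+\theta\mu=d(kx\bar k^{-1})\le\mu+d(x)+\theta\mu,$$
so $\lambda\le d(x)$. Therefore $\Xi(m)$ is supported on finitely many translates of the cone $\Z_{\ge0}\Delta$. The series with this property form an integral domain containing $\cP$.

Now let $zm=0$ with $j(z)\ne0$. Then $j(z^\vee)\neq0$, and hence $\Xi(hm)=0$ for all $h\in\cH$. So $m$ is orthogonal to $\cH\,p(\cP)=M$, and $m=0$.
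\end{proof}

\section{Structure of the module \texorpdfstring{$M$}{M}}\label{sec4}

Let $\cK$ be the fraction field of $\cP$, and put
$$\cU=\{f:W\to\cK\mid f(uw)=u(f(w))\text{ for all }u\in W^\theta\}.$$
Let $a\in\cA$ and $w'\in W$ act by
$$(af)(w)=j(w(a))f(w),\qquad(\sigma_{w'}f)(w)=f(ww').$$
Since $\theta$ preserves $\Sigma^+$, we have $j(\delta)\ne0$. So \eqref{poly} makes $\cU$ an $\cH$-module.

For $k\in\cK$ let $[k]\in\cU$ be the function supported on $W^\theta$ with value $k$ at $1$. Then $a[k]=[j(a)k]$ for $a\in\cA$ and $\sigma_u[k]=[u(k)]$ for $u\in W^\theta$, and
$$\cU=\bigoplus_{w\in W/W^\theta}\sigma_w[\cK].$$
The group $Z^1$ acts on $\cP$ by translation, $\eps^\lambda\mapsto\lambda(z)\eps^\lambda$. This action fixes $j(\cA)$, so it induces an action on the $\cH$-module $\cU$. Finally define $D\in\cP$ by
$$D(t\theta)=(2\rho)(t)\,\det(1+t\theta\,|\,\n)\,\det(q+t\theta\,|\,\n).$$

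\begin{theorem}\label{lattice}
There is an injective $Z^1$-equivariant homomorphism of $\cH$-modules $M\to\cU$ which sends $p(f)$ to $[fD]$ for all $f\in\cP$. Its image is $\cH\,[D\cP]$.
\end{theorem}

The proof needs some preparation. Put $M'=M\otimes_{\bar\cZ}\Frac\bar\cZ$. This is a module over $\cA[\delta^{-1}]\rtimes W$, and $p$ extends to an embedding of $\cK$ in $M'$.

The ideal $w(\ker j)$ generates a maximal ideal $\mathfrak m_w$ of the Artinian ring $\cA\otimes_\cZ\Frac\bar\cZ$, and $\mathfrak m_w$ kills $\sigma_wp(\cK)$ and $\sigma_w[\cK]$. We claim that
\begin{equation}\label{separate}
\mathfrak m_w=\mathfrak m_{w'}\iff wW^\theta=w'W^\theta .
\end{equation}
Indeed, $\ker j$ is the ideal of $S\subset\Tc$. If $w$ preserves $S$, then $w^{-1}\theta(w)$ acts trivially on $S$ and is therefore equal to $1$.

The following functional equations are of the same kind as those satisfied by spherical functions in \cite{Hi} and \cite{Of}.

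\begin{proposition}\label{FE}
For $u\in W^\theta$ and $k\in\cK$ we have $\sigma_u\,p(k/D)=p(u(k)/D)$ in $M'$.
\end{proposition}

\begin{proof}
We may take $u=w_J$. Replacing $G$ by $G_{ad}\times G/G_{der}$ enlarges $\Lambda$ by a finite index, and by Lemma \ref{LV} it embeds $M'$ in the corresponding module of the new group. So we may assume that $\Lambda$ is the direct sum of the weight lattice and $\Lambda^W$.

The elements $k$ for which the formula holds form a vector space over $\cK_0=\Frac j(\cA)$. It is therefore enough to treat $k=\eps^\lambda D$ for one $\lambda$ in each class of $\Lambda^\theta/(1+\theta)\Lambda$. Let $D_J$ be the analogue of $D$ for the Levi subgroup attached to $J$. The quotient $D/D_J$ is invariant under $w_J$, because a $\theta$-fixed representative of $w_J$ normalizes the nilradical of the corresponding parabolic subalgebra. Writing $k\,p_\lambda$ for $p(k\eps^\lambda)$, we must prove that
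\begin{equation}\label{FEJ}
\sigma_{w_J}\,p_\lambda=\frac{w_J(D_J)}{D_J}\;p_{w_J\lambda}.
\end{equation}

\emph{Case 1: $J=\{\alpha\}$.} Put $y=\eps^{-\alpha}$, so that $j(e^{-\alpha})=y^2$. Then
$$D_J=y^{-1}(1+y)(q+y),\qquad \frac{w_J(D_J)}{D_J}=\frac{1+qy}{q+y}.$$

Suppose first that $\langle\lambda,\check\alpha\rangle$ is odd. We may assume that it equals $-1$ and that $s_\alpha\lambda=\lambda+\alpha$ is dominant. Lemma \ref{LV}(1) gives $T_\alpha p_\lambda=v^2p_{\lambda+\alpha}=-qy^{-1}p_\lambda$. By \eqref{poly},
$$\sigma_\alpha p_\lambda=\Big(1-\frac{(1-y^2)(1-qy^{-1})}{q^2-y^2}\Big)p_\lambda=\frac{1+qy}{q+y}\,y^{-1}p_\lambda,$$
which is \eqref{FEJ}.

If $\langle\lambda,\check\alpha\rangle$ is even, we may assume that it is $0$ and that $\lambda$ is dominant. For such $\lambda$ put $b_\lambda=v^{-|\lambda|}a_{\varpi^\lambda s_\alpha w_0}$. Lemma \ref{LV}(2) reads
\begin{equation}\label{bp}
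T_\alpha b_\lambda=qb_\lambda+(q+1)p_\lambda,\qquad (T_\alpha+1)p_\lambda=(Q-q)(b_\lambda+p_\lambda).
\end{equation}
Let $\eta$ be the fundamental weight of $\alpha$. The weight $\nu=2\eta-\alpha$ is dominant, $\theta$-fixed and orthogonal to $\check\alpha$. By \eqref{length}, $u=s_\alpha\varpi^\eta$ has length $|\eta|-1$, so $e^\eta=q^{-|\eta|}T_\alpha T_u$. Moreover
$$u\,\varpi^\lambda s_\alpha w_0\,(u^*)^{-1}=\varpi^{\lambda+\nu}s_\alpha w_0,\qquad |\nu|=2\ell(u).$$
With $c=1+q^{-1}$, Lemma \ref{LV}(1) and \eqref{bp} give
$$e^\eta b_\lambda=-q^{-1}T_\alpha b_{\lambda+\nu}=-b_{\lambda+\nu}-c\,p_{\lambda+\nu},\qquad e^\nu b_\lambda=b_{\lambda+2\nu}.$$
Apply the first identity twice and multiply by $e^{-\nu}$. We find $(e^\alpha-1)b_\lambda=c\,(p_\lambda-p_{\lambda+\alpha})$, that is, $b_\lambda=-\frac{cy}{1+y}\,p_\lambda$. Hence \eqref{bp} gives $(T_\alpha+1)p_\lambda=\frac{(q-1)(q-y)}{1+y}\,p_\lambda$, and by \eqref{poly}
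$$\sigma_\alpha p_\lambda=\Big(1-\frac{(q-1)(1-y)}{q+y}\Big)p_\lambda=\frac{1+qy}{q+y}\,p_\lambda .$$

\medskip
In the two remaining cases $J=\{\alpha,\beta\}$ with $\beta=\theta\alpha\ne\alpha$, and we may take $\lambda$ dominant and orthogonal to $\check\alpha$ and $\check\beta$. Put $y=j(e^{-\alpha})=j(e^{-\beta})$, so that $w_J(y)=y^{-1}$. To prove \eqref{FEJ} it suffices to find $c\in\cK_0^\times$ such that $c\,p_\lambda$ is fixed by $\sigma_{w_J}$ and $cD_J$ is fixed by $w_J$. By \eqref{poly},
$$\bar T_\alpha:=QT_\alpha^{-1}=f_0(e^{-\alpha})+\sigma_\alpha f_1(e^{-\alpha}),\qquad f_0(y)=\frac{(Q-1)y}{1-y},\quad f_1(y)=\frac{Qy-1}{1-y}.$$
For $w=\varpi^\lambda w_0$ we have $ws_\alpha^*=s_\beta w$. So Lemma \ref{LV}(1) gives $\bar T_\alpha a_w=Q\,a_{s_\alpha s_\beta w}$, and similarly with $\alpha$ and $\beta$ exchanged.

\medskip
\emph{Case 2: $J$ is of type $A_1\times A_1$.} Here $D_J=y^{-1}(1-y)(Q-y)$. We have $\bar T_\alpha p_\lambda=\bar T_\beta p_\lambda$, hence $\sigma_\alpha f_1(y)p_\lambda=\sigma_\beta f_1(y)p_\lambda$. Since $f_1(y)D_J=(Q-y^{-1})(Q-y)$, we may take $c=f_1(y)$.

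\medskip
\emph{Case 3: $J$ is of type $A_2$.} The pinned involution acts by $-1$ on the root space of $-\alpha-\beta$, so
$$D_J=y^{-2}(1-y)^2(Q-y)(q-y).$$
Lemma \ref{LV}(2) gives $(\bar T_\beta+q)a_{s_\alpha s_\beta w}=(Q-q)a_{w_Jw}$. The right hand side is symmetric in $\alpha$ and $\beta$, and therefore
$$(\bar T_\beta+q)\bar T_\alpha\,p_\lambda=(\bar T_\alpha+q)\bar T_\beta\,p_\lambda .$$
Expand both sides. By \eqref{separate} we may equate the terms belonging to the coset $s_\alpha W^\theta$, which contains $s_\alpha$ and $s_\beta s_\alpha$. With $m=f_1(y)p_\lambda$ we obtain
$$\sigma_\alpha\big(f_0(y^2)+q\big)m+\sigma_\beta\sigma_\alpha f_1(y^2)m=\sigma_\alpha f_0(y)m .$$
After applying $\sigma_\alpha$ this becomes
$$\sigma_{w_J}\,\frac{(qy-1)(qy+1)}{1-y^2}\,m=\frac{(qy-1)(q+y)}{1-y^2}\,m .$$
As $w_J$ sends $\frac{qy+1}{1+y}$ to $\frac{q+y}{1+y}$, the vector $\frac{qy-1}{1-y}\,m$ is fixed by $\sigma_{w_J}$. So we take $c=\frac{qy-1}{1-y}f_1(y)$, for which $cD_J=(q-y^{-1})(q-y)(Q-y^{-1})(Q-y)$.
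\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
By Proposition \ref{FE}, the rule $\sigma_w[k]\mapsto\sigma_wp(k/D)$ defines a homomorphism $\cU\to M'$ of modules over $\cA[\delta^{-1}]\rtimes W$. It is surjective by Lemma \ref{generate}. It is injective on each summand $\sigma_w[\cK]$, hence injective by \eqref{separate}. Compose its inverse with the map $M\to M'$, which is injective by Proposition \ref{torsion}. The group $Z^1$ fixes $D$, so $z\in Z^1$ acts on both $p_\lambda$ and $[\eps^\lambda D]$ by $\lambda(z)$. This proves the equivariance.
\end{proof}

\section{On base change at the Iwahori level}\label{sec5}

We begin by recalling the Kazhdan--Lusztig--Ginzburg theory in the form we need. Fix $s\in\Tc$ and let $L$ be its centralizer in $\Gc$, which may be disconnected. Let $\hat\cZ$ be the completion of $\cZ$ at the orbit $Ws$. A hat will denote extension of scalars to $\hat\cZ$. Let $\cB^s$ be the variety of Borel subgroups of $\Gc$ containing $s$, and put
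$$V=\{N\in\Lie\Gc\mid\Ad(s)N=QN\},\qquad\Vt=\{(N,B)\in V\times\cB^s\mid N\in\n_B\}.$$
Write $\cB^s_N$ for the fiber of $\Vt$ over $N$, and $\cG$ for the direct image on $V$ of the constant sheaf of $\Vt$. We ignore gradings, apart from parity. By \cite[\S8.6]{CG} there is an isomorphism of algebras
$$\cR:=H^L_*(\Vt\times_V\Vt)=\Ext_L^*(\cG,\cG).$$

Conjugation to $\Bc$ identifies the reductive quotient of any Borel subgroup $B$ with $\Tc$. The $L$-orbit of $B\in\cB^s$ is determined by the resulting image $t\in Ws$ of $s$, and its equivariant cohomology is $\C[\Lie\Tc]$. The coordinates $\xi\mapsto t\exp\xi$ identify the completion of $H^*_L(\mathrm{pt})$ with $\hat\cZ$, and give
$$H^L_*(\Vt)^\wedge=H_L^*(\cB^s)^\wedge=\hat\cA .$$
For $\alpha\in\Delta$ let $Z_\alpha\subset\Vt\times_V\Vt$ consist of the triples $(N,B,B')$ such that $B$ and $B'$ lie in one parabolic subgroup $P$ of type $\alpha$, and $N\in\n_P$.

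An unramified parameter $\phi:W_E\times\SL_2(\C)\to\Gc$ gives a semisimple element $s_0=\phi(\mathrm{Fr}_E)$, a cocharacter $h(c)=\phi(\diag(c,c^{-1}))$ and a nilpotent element $N=d\phi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The classes of parameters with $s_0h(q)=s$ correspond to the $L$-orbits on $V$, and $Z_\phi$ is a Levi factor of the stabilizer $L_N$. We say that $\tau\in\mathrm{Irr}(A_\phi)$ is \emph{of Springer type} if it occurs in $H_*(\cB^s_N)$. We shall use three known results.

\begin{enumerate}
\item[(K1)] There is an isomorphism $\hat\cH\cong\hat\cR$ under which $H^L_*(\Vt)^\wedge=\hat\cA$ is the completed polynomial representation (\cite[Theorem 3.5]{KL}, \cite[\S7.6 and \S8.1]{CG}).
\item[(K2)] The group $L$ has finitely many orbits on $V$. If $N$ is nilpotent and $s'$ is semisimple with $\Ad(s')N\in\C^\times N$, then $\cB^{s'}_N$ has no odd homology (\cite{KL}, \cite{DLP}).
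\item[(K3)] The complex $\cG$ is a sum of shifts of the sheaves $\mathrm{IC}(L\cdot N,\tau)$ with $\tau$ of Springer type, and all of them occur. They parametrize the simple $\cH$-modules with central character $s$ (\cite[Theorem 7.12]{KL}, \cite[\S8.6 and \S8.8]{CG}, \cite[Theorem 3.5.4]{Re}).
\end{enumerate}

Statement (K1) is the usual $K$-theoretic isomorphism, carried to homology by Riemann--Roch. Concretely, $\hat\cR$ acts faithfully on $\hat\cA$ and is generated by $\hat\cA$ and the components of the $Z_\alpha$. Up to units, $Z_\alpha$ acts as $(1-e^{-\alpha})^{-1}(1-\sigma_\alpha)$ at the points $t$ with $\alpha(t)=1$, and its off-diagonal part acts as $(Q-e^{-\alpha})\sigma_\alpha$ at the other points. These operators generate the same algebra over $\hat\cA$ as \eqref{poly}. When the derived group of $\Gc$ is not simply connected, one passes to a central cover and takes invariants under $\pi_0(L)$, as in \cite{Re}.

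For a smooth representation $\Pi$, we regard $\Pi^I$ as a right $\cH$-module through $h\mapsto h^\vee$. For $\tau$ of Springer type, the \emph{standard representation} $\Pi(\phi,\tau)$ is the representation generated by its $I$-fixed vectors with
$$\Pi(\phi,\tau)^I=\Hom_{A_\phi}(\tau,H_*(\cB^s_N)).$$
Its unique irreducible quotient $\pi(\phi,\tau)$ is the representation with parameter $(\phi,\tau)$. The parameter $\phi$ is generic exactly when $L\cdot N$ is open in $V$, and then $\Pi(\phi,\tau)=\pi(\phi,\tau)$. This includes all tempered parameters. In that case $\pi(\phi,1)$ contains the sign character of the finite Hecke algebra. By \cite{CS} it is generic, for a Whittaker character which may be taken trivial on the $F$-points of the unipotent radical of $B_G$. Using left modules, or the opposite Frobenius, would only apply the Chevalley involution to the parameter or dualize $\tau$. Neither operation changes the dimensions computed below.

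\medskip
We now form the fiber product of \cite[\S8]{FH} for base change. Put
$$\Gamma=\{g\in\Gc\theta\mid g^2=s\},\qquad V_g=\{N\in V\mid\Ad(g)N=qN\},$$
and $\cV=\{(g,N)\mid g\in\Gamma,\ N\in V_g\}$. The projection $\Phi:\cV\to V$ is the restriction of unramified Weil--Deligne parameters from $F$ to $E$. Set
$$\cX=\cV\times_V\Vt,\qquad\cM=H^L_*(\cX)=\Ext^*_L(\Phi_!\C,\cG).$$
Convolution makes $\cM$ a left $\cR$-module. The group $Z^1$ acts on it through $g\mapsto zg$.

\begin{theorem}\label{model}
There is a $Z^1$-equivariant isomorphism of $\hat\cH$-modules $\hat M\cong\hat\cM$.
\end{theorem}

\subsection{Properties of the variety \texorpdfstring{$\cX$}{X}}

Each $g\in\Gamma$ acts on $L$ as an involution, and $\Gamma$ is the corresponding variety of cocycles of $\Z/2$. So $\Gamma$ is a finite union of $L$-orbits, each open and closed. The centralizer $L_g$ of $g$ is a symmetric subgroup of $L$. Hence $L$ has finitely many orbits on $\cY=\Gamma\times\cB^s$ (see \cite{RS}). Over such an orbit $O$, the part $\cX_O$ of $\cX$ is a vector bundle with fibers $V_g\cap\n_B$.

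\begin{lemma}\label{strata}
\begin{enumerate}
\item For each orbit $O$, the space $H^L_*(\cX_O)$ is even, and it is generated by the fundamental class over $H^*_L(\cB^s)$.
\item The direct image $\cM\to H^L_*(\Gamma\times\Vt)=H^*_L(\cY)$ is an injective map of $\cR$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(g,B)\in O$. By \cite[\S7]{St}, the connected solvable group $L\cap B\cap gBg^{-1}$ contains a $g$-stable maximal torus $T'$. This is a maximal torus of $\Gc$ and it contains $s$. The stabilizer of $(g,B)$ is the semidirect product of $T'^g$ with a unipotent group. So $H^*_L(O)=\C[\Lie T'^g]$, which is a quotient of $H^*_L(\cB^s)$. This proves (1).

By parity, a filtration of $\cY$ by closed unions of orbits induces filtrations on both sides of (2), with graded pieces $H^*_L(O)$. On such a piece the map is multiplication by the product of the weights of $(T'^g)^0$ on $(V\cap\n_B)/(V_g\cap\n_B)$. These weights are restrictions of roots $\beta$ of $T'$ with $\beta(s)=Q$. A zero restriction would mean that $g\beta=-\beta$, which is impossible because $g$ commutes with $s$ and $Q\ne Q^{-1}$. So the map is injective. It commutes with convolution since it comes from the embedding $\cV\subset\Gamma\times V$ over $V$.
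\end{proof}

Let $\cY^0\subset\cY$ be the closed subset where $g$ normalizes $B$, and let $\cX^0$ be the part of $\cX$ above it. The next proof follows the analysis of simple roots in \cite{RS}.

\begin{lemma}\label{closed}
The $\cR$-module $\cM$ is generated by $H^L_*(\cX^0)$.
\end{lemma}

\begin{proof}
Let $d(O)$ be the length of the relative position of $B$ and $gBg^{-1}$ for $(g,B)\in O$. We show that the classes supported over $\overline O$ lie in $\cR\,H^L_*(\cX^0)$, by lexicographic induction on $(d(O),\dim O)$. The case $d(O)=0$ is clear, and the boundary of $O$ consists of earlier orbits. So let $d(O)>0$. By Lemma \ref{strata}(1), it suffices to find an orbit $O'$ with $d(O')<d(O)$, and an element of $\cR$ which sends $[\overline{\cX_{O'}}]$ to a class supported over $\overline O$ whose restriction to $\cX_O$ is a nonzero multiple of $[\cX_O]$.

Take $(g,B)\in O$ and $T'$ as above. There is a simple root $\gamma$ of $(B,T')$ with $g\gamma<0$. Let $P\supset B$ be the corresponding minimal parabolic subgroup, of type $\alpha$, and let $Y$ be a root vector for $-\gamma$. An element of $V_g\cap\n_B$ has no $\gamma$-component, so
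\begin{equation}\label{same}
V_g\cap\n_B=V_g\cap\n_P .
\end{equation}

We choose a Borel subgroup $B'\subset P$ as follows, and let $O'$ be the orbit of $(g,B')$. If $g\gamma\ne-\gamma$, let $B'$ be the conjugate of $B$ by $s_\gamma$. Then $d(O')=d(O)-2$ and $\Ad(g)Y\in\n_P$. If $g\gamma=-\gamma$, then $g$ acts on the $\mathfrak{sl}_2$ attached to $\gamma$ by an automorphism which exchanges the two root spaces. Such an automorphism is an involution, so $\gamma(s)=1$. Its two fixed Borel subalgebras give two Borel subgroups of $P$, and we let $B'$ be one of them. Then $d(O')=d(O)-1$.

\emph{Suppose that $\gamma(s)=1$.} The whole line $P/B$ lies in $\cB^s$, and $V\cap\n_{B''}=V\cap\n_P$ for all its points $B''$. On these components, convolution with $Z_\alpha$ is therefore $\pi^*\pi_*$, where $\pi$ is the $\mathbb P^1$-bundle $(g,N,B)\mapsto(g,N,P)$.

The orbit of $B$ under $L_g\cap P$ is dense in $P/B$. If $g\gamma\ne-\gamma$, this is seen by exponentiating $Y+\Ad(g)Y$. Otherwise it is seen from the torus fixed by the involution. The orbit of $B'$ is a different one, so it is finite. Thus $\pi$ has finite fibers on $\cX_{O'}$, and $\cX_O$ is dense in $\pi^{-1}\pi(\cX_{O'})$. It follows that $\pi^*\pi_*[\overline{\cX_{O'}}]$ is a positive multiple of $[\overline{\cX_O}]$.

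\emph{Suppose that $\gamma(s)\ne1$.} Then $g\gamma\ne-\gamma$, and $B,B'$ are the only points of $P/B$ fixed by $s$. Convolution with the off-diagonal part of $Z_\alpha$ is refined restriction to the locus $\{N\in\n_P\}$ of $\Vt$, followed by the replacement of $B'$ with $B$.

Near $B'$ this locus is all of $\Vt$ if $\gamma(s)\ne Q^{-1}$, and it is a divisor otherwise. In the second case $Y+q^{-1}\Ad(g)Y$ lies in $V_g\cap\n_{B'}$ and not in $\n_P$, so the divisor meets $\cX_{O'}$ transversally. In both cases the intersection has fibers $V_g\cap\n_P$. By \eqref{same} it maps isomorphically onto $\cX_O$, as required.
\end{proof}

\subsection{The proof of Theorem \ref{model}}

We shall embed $\hat\cM$ in $\hat\cU$ and compare the image with Theorem \ref{lattice}. The stack $\cY/L$ is also the quotient by $\Gc$ of the variety of pairs $(g,B)$ such that $g^2$ lies in $B$ and is conjugate to $s$. We use this description to name its points.

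A point of $\cY^0$ is conjugate to a pair $(t\theta,\Bc)$, where $t\theta\in\Tc\theta$ is unique up to conjugation by $\Tc$. So the orbits in $\cY^0$ are open and closed in $\cY^0$, and they correspond to the points of $\mathrm{Spec}\,\cP$ above $Ws$. Each has equivariant cohomology $\C[\Lie S]$. The coordinates $\xi\mapsto t\exp(\xi/2)\theta$, for $\xi\in\Lie S$, give an isomorphism
$$H^*_L(\cY^0)^\wedge\cong\hat\cP .$$

For $w\in W$, the torus $S$ fixes the points $(t\theta,w\Bc w^{-1})$. Restriction to them defines, in the same coordinates, a map $\mathrm{res}_w:H^*_L(\cY)^\wedge\to\hat\cP$. Conjugation by a $\theta$-fixed representative of $u\in W^\theta$ shows that $\mathrm{res}_{uw}=u\circ\mathrm{res}_w$. Hence we have a $Z^1$-equivariant map
$$\mathrm{res}=(\mathrm{res}_w)_{w\in W}:\ H^*_L(\cY)^\wedge\longrightarrow\hat\cU .$$

This map is injective. Indeed, every $g\in\Gamma$ is conjugate to some $t\theta$, and $S$ is a maximal torus of the centralizer of $t\theta$. The cohomology of $\cB^s$ is even, and the Borel subgroups containing $S$ are the $w\Bc w^{-1}$. So the localization theorem applies.

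The map is also $\hat\cH$-linear. To check this at $g=t\theta$, we may assume that $g^2=s$. Since $(t\exp(\xi/2)\theta)^2=s\exp\xi$, a class $a\in\hat\cA=H^*_L(\cB^s)^\wedge$ restricts to the function $w\mapsto j(w(a))$. So (K1) gives linearity on these classes. They span $H^*_S(\cB^s)^\wedge$ over the fraction field of $\C[[\Lie S]]$, because the points $w^{-1}(s\exp\xi)$ are distinct for generic $\xi$. Convolution is linear over $\C[[\Lie S]]$, and the claim follows.

Together with Lemma \ref{strata}(2), this embeds $\hat\cM$ in $\hat\cU$. It remains to compute the image of $H^L_*(\cX^0)^\wedge\cong\hat\cP$. The point $(t\theta,w\Bc w^{-1})$ lies in $\cY^0$ only if $w\in W^\theta$. So $f\in\hat\cP$ is sent to $[f\,\mathrm{eu}]$, where $\mathrm{eu}$ is the Euler class of the normal bundle of $\cX^0$ in $\Gamma\times\Vt$.

At $(t\theta,0,\Bc)$ the normal space is the sum of the $(-1)$-eigenspace of $t\theta$ on $\n^*$ and its $(-q)$-eigenspace on $\n$. Diagonalize $t\theta$ and $S$ simultaneously on $\n$. Each determinant in $D(t\exp(\xi/2)\theta)$ becomes a product, and the factors which vanish at $\xi=0$ are those belonging to the eigenvalues $-1$ and $-q$ respectively. Each of them is a unit times the corresponding weight of $S$. Therefore $\mathrm{eu}$ and $D$ differ by a unit of $\hat\cP$.

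By Lemma \ref{closed}, the image of $\hat\cM$ is $\hat\cH\,[D\hat\cP]$. By Theorem \ref{lattice} and the flatness of $\hat\cZ$, this module is $\hat M$. \qed

\section{Galois periods in terms of \texorpdfstring{$\cX$}{X}}\label{sec6}

Let $\phi$ be an unramified parameter of $G(E)$, with $s_0,h,N,s$ as in \S\ref{sec5}. Its extensions to parameters of $G^{op}$ over $F$ form the variety
$$\cF_\phi=\{g_0\in\Gc\theta\mid g_0^2=s_0,\ g_0\text{ centralizes }\phi(\SL_2)\}.$$
Like $\Gamma$, it is a finite union of open and closed orbits $Z_\phi/Z_{\pt}$. Recall that $H_\phi=\C[\Lie Z_\phi]^{Z^0_\phi}=H^*_{Z_\phi^0}(\mathrm{pt})$. We put
\begin{equation}\label{Fphi}
\mathsf F_\phi=H^*_{Z_\phi^0}(\cF_\phi)=\bigoplus_{\pt}\C[A_\phi]\otimes_{\C[A_{\pt}]}H_{\pt}.
\end{equation}
This is a module over $\cE=H_\phi\rtimes A_\phi$, with a commuting action of $Z^1$. Our main result is the following.

\begin{theorem}\label{main}
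Let $\tau$ be of Springer type. For all $x\in X$ and $i\ge0$,
$$\Ext^i_{G_x(F)}(\Pi(\phi,\tau),\omega)^*\cong\Hom_{A_\phi\times Z^1}\big(\tau\boxtimes\kappa_x,\ \Tor_i^{H_\phi}(\C,\mathsf F_\phi)\big).$$
Moreover, formula \eqref{corrected} holds.
\end{theorem}

\subsection{The proof of Theorem \ref{main}}

Write $\Pi=\Pi(\phi,\tau)$. The representations generated by their $I$-fixed vectors form a direct factor of the category of smooth representations, and this factor is equivalent to the category of $\cH$-modules. So Frobenius reciprocity gives
$$\Ext^i_{G_x(F)}(\Pi,\omega)=\Tor_i^{\cH}(\Pi^I,M_x)^* .$$
Completion is flat, so Theorem \ref{model} gives $\Tor_i^\cH(\Pi^I,M)=\Tor_i^\cR(\Pi^I,\cM)$. It is therefore enough to construct $Z^1$-equivariant isomorphisms
\begin{equation}\label{goal}
\Tor_i^\cR(\Pi^I,\cM)\cong\Hom_{A_\phi}\big(\tau,\Tor_i^{H_\phi}(\C,\mathsf F_\phi)\big).
\end{equation}
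The first assertion then follows by taking eigenspaces of $Z^1$. Formula \eqref{corrected} follows from the case $i=0$ and \eqref{Fphi}.

We filter $\cX$ by nilpotent orbits, as in \cite[\S8]{FH}. The homological argument is modelled on Kato's work on extension algebras \cite{Ka}. For an $L$-stable locally closed subset $U\subset V$, let $\cR_U$ and $\cM_U$ be the equivariant homology of the parts of $\Vt\times_V\Vt$ and $\cX$ above $U$.

\medskip
\emph{Step 1: one orbit.} Let $\Obb=L\cdot N$. The map $g_0\mapsto g_0h(q^{1/2})$ embeds $\cF_\phi$ in $\Phi^{-1}(N)$. The stabilizer of $\C N$ in ${}^LG^{op}$ is the semidirect product of a unipotent group $U_N$ with the group generated by $h$ and the centralizer of $\phi(\SL_2)$. Projection to the second factor retracts $\Phi^{-1}(N)$ onto $\cF_\phi$. The fiber over $g$ consists of the $ug$ with $u\in U_N\cap L$ and $gug^{-1}=u^{-1}$, so it is an affine space. Both varieties are smooth, and hence
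$$H_*^{L_N^0}(\Phi^{-1}(N))=\mathsf F_\phi .$$

Put $\mathsf P=H_*^{Z_\phi^0}(\cB^s_N)$. By (K2) it is free over $H_\phi$, hence projective over $\cE$, and $\C\otimes_{H_\phi}\mathsf P=H_*(\cB^s_N)$. We pass between left and right $\cE$-modules by inversion in $A_\phi$. The K\"unneth formula gives isomorphisms of left $\cR$-modules
\begin{equation}\label{kunneth}
\cR_\Obb=\mathsf P\otimes_\cE\mathsf P,\qquad\cM_\Obb=\mathsf P\otimes_\cE\mathsf F_\phi .
\end{equation}
These spaces are even, for every orbit. Let $U$ be an open union of orbits in which $\Obb$ is closed, and put $U'=U\setminus\Obb$. By parity the sequences
\begin{equation}\label{ses}
0\to\cR_\Obb\to\cR_U\to\cR_{U'}\to0,\qquad 0\to\cM_\Obb\to\cM_U\to\cM_{U'}\to0
\end{equation}
are exact.

\medskip
\emph{Step 2: projectivity.} Let $\cL$ be the local system on $\Obb$ attached to the regular representation of $A_\phi$, extended by zero to $U$. Its $\Ext$ algebra is $\cE$. On $U$, the space $\mathsf P$ is $\Ext^*_L(\cL,\cG)$ as a left $\cR_U$-module and $\Ext_L^*(\cG,\cL)$ as a right $\cR_U$-module.

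Let $\epsilon\in\C[A_\phi]$ be the sum of the central idempotents of Springer type. This set of representations is self-dual, since homology is defined over $\mathbb Q$. By Lemma \ref{springer} of the Appendix, $\epsilon$ is central in $\cE$. So it acts as the identity on $\mathsf P$, and we may replace $\cL$ by $\epsilon\cL$ in both descriptions.

By (K3), $\epsilon\cL$ is a sum of shifted direct summands of $\cG|_U$. Let $e\in\cR_U$ be a projector onto the summands of $\cG|_U$ supported on $\Obb$. We conclude that $\mathsf P$ is a direct summand of a sum of copies of $\cR_Ue$ as a left module, and of $e\cR_U$ as a right module.

\medskip
\emph{Step 3: removing closed orbits.} The image of $e$ in $\cR_{U'}$ is zero, so $\cR_{U'}\Lt_{\cR_U}\mathsf P=0$. By \eqref{kunneth}, free resolutions over $\cE$ give resolutions of $\cR_\Obb$ and $\cM_\Obb$ by sums of copies of $\mathsf P$. Hence the functor $\cR_{U'}\Lt_{\cR_U}-$ kills both modules.

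By the first sequence in \eqref{ses}, this functor sends $\cR_{U'}$ to itself, and so it is the identity on all $\cR_{U'}$-modules. By the second sequence it sends $\cM_U$ to $\cM_{U'}$. This argument applies to every orbit. Removing one closed orbit at a time from $V$, we obtain
$$\cR_U\Lt_\cR\cM=\cM_U$$
for every $L$-stable open subset $U$.

\medskip
\emph{Step 4: conclusion.} Steps 2 and 3 give
$$\mathsf P\Lt_\cR\cM=\Ext^*_L(\cG|_U,\epsilon\cL)\otimes_{\cR_U}\Ext^*_L(\Phi_!\C|_U,\cG|_U)=\Ext^*_L(\Phi_!\C|_U,\epsilon\cL)=\epsilon\,\mathsf F_\phi .$$
The middle map is composition. It is bijective because $\epsilon\cL$ is a sum of shifted summands of $\cG|_U$. All the maps commute with $\cE$ and $Z^1$. Finally $\Pi^I=\tau^*\Lt_\cE\mathsf P$, and $\epsilon$ acts as the identity on $\tau^*$. Therefore
$$\Pi^I\Lt_\cR\cM=\tau^*\Lt_\cE\mathsf F_\phi,$$
which is \eqref{goal}. \qed

\subsection{Comparison with Prasad's conjecture}

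By Luna's slice theorem, the base change map on conjugacy classes of parameters is given near $\pt$ by the inclusion $\Lie Z_{\pt}\subset\Lie Z_\phi$, modulo the two adjoint actions and up to a scalar. So its local degree, that is, the length of the fiber at $\pt$, is
\begin{equation}\label{degree}
\deg(\pt)=\dim\Big(H_{\pt}^{A_{\pt}}\otimes_{H_\phi^{A_\phi}}\C\Big).
\end{equation}

\begin{theorem}\label{consequences}
Let $\pi=\pi(\phi,\tau)$ be an irreducible Iwahori-spherical representation of $G(E)$.
\begin{enumerate}
\item If $\Hom_{G_x(F)}(\pi,\omega)\ne0$ for some $x$, then $\phi$ extends to $G^{op}$.
\item If $\phi$ is generic and extends to $G^{op}$, then $\Hom_{G(F)}(\pi(\phi,1),\omega)\ne0$.
\item If $\phi$ is generic and $Z_\phi$ is finite or connected, then \eqref{prasad} holds. If $Z_\phi$ is finite, the higher $\Ext$ groups of $\Pi(\phi,\tau)$ vanish.
\item For $G=\SU_4$ there is a tempered $\pi$ for which the left hand side of \eqref{prasad} is $4$ and the right hand side is at least $5$.
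\end{enumerate}
\end{theorem}

\begin{proof}
Assertion (1) holds because $\pi$ is a quotient of $\Pi(\phi,\tau)$. For (2), the class $1\in\mathsf F_\phi$ has nonzero image in $\C\otimes_{H_\phi}\mathsf F_\phi$ and is fixed by $A_\phi\times Z^1$.

If $Z_\phi$ is finite, then $H_\phi=C_{\pt}=\C$ and $\deg(\pt)=d_0(\pt)=1$. If $Z_\phi$ is connected, then $\tau=1$ and $d_0(\pt)=1$, and \eqref{degree} is the dimension of the $A_{\pt}$-invariants in $C_{\pt}$. In both cases \eqref{corrected} becomes \eqref{prasad}. The vanishing follows from $H_\phi=\C$. This proves (3).

For (4) we have $G(E)=\SL_4(E)$ and $\Gc=\PGL_4$. The involution $\theta$ acts trivially, $\omega=1$, and $X$ is a single orbit. Take $N=0$ and $s=\diag(1,1,-1,-1)$. Then $Z_\phi^0=(\GL_2\times\GL_2)/\C^\times$ and $A_\phi=\Z/2$. The group $A_\phi$ permutes the components of $\cB^s$ freely, so both of its characters are of Springer type. Up to conjugacy, $s$ has three square roots:
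$$g_1=\diag(1,1,i,i),\qquad g_2=\diag(1,1,i,-i),\qquad g_3=\diag(1,-1,i,-i).$$
The centralizers of $g_1$ and $g_2$ are connected. That of $g_3$ is $\Tc\rtimes\Z/4$, and it surjects onto $A_\phi$. In terms of the roots $a=\xi_1-\xi_2$ and $b=\xi_3-\xi_4$, the three spaces $C_{\pt}$ are
$$\C,\qquad\C[b]/(b^2),\qquad\C[a,b]/(a^2,b^2).$$
A generator of $\Z/4$ acts by $a\mapsto b\mapsto-a$, so the last space is the regular representation of $\Z/4$. By \eqref{corrected}, each of the two members of the packet has multiplicity $1+2+1=4$.

On the other hand, the values of $d_0$ are $2,2,1$. The base change map is the squaring map of $\Tc/W$. The stabilizers of $s,g_1,g_2,g_3$ in $W$ have orders $8,4,2,4$, so this map has $2,4,2$ sheets near $g_1,g_2,g_3$. The length of a fiber is at least the number of sheets. For $\tau=1$ the right hand side of \eqref{prasad} is therefore at least $\frac22+\frac42+\frac21=5$.
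\end{proof}

The proof shows that \eqref{prasad} also fails if $\deg(\pt)$ is read as the number of sheets. As a check, the sum $4+4$ agrees with the multiplicity $8$ given by \cite{BP2} for the unitary periods of the corresponding principal series of $\GL_4(E)$.

\begin{example}
Let $G$ be of type $E_8$, let $N$ belong to the orbit $E_8(a_7)$ and take $s_0=1$. Then $Z_\phi=\mathfrak S_5$, and $\cF_\phi$ consists of the $26$ elements of square one. The packet contains six Iwahori-spherical discrete series, indexed by the partitions
$$(5),\quad(4,1),\quad(3,2),\quad(3,1,1),\quad(2,2,1),\quad(2,1,1,1).$$
Decomposing the permutation representation on $\cF_\phi$, we find that their spaces of $G(F)$-invariant linear forms have dimensions $3,2,2,0,1,0$.
\end{example}

\section{Appendix}

The following lemma reflects the block decomposition in Lusztig's generalized Springer correspondence. We give a direct proof, valid for every $\Gc$.

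\begin{lemma}\label{springer}
If $\tau$ is of Springer type, then so is every irreducible constituent of the representation $H_\phi\otimes\tau$ of $A_\phi$.
\end{lemma}

\begin{proof}
Let $T_\phi$ be a maximal torus of $Z_\phi$ and $\check M$ its centralizer in $\Gc$. This Levi subgroup contains the image of $\phi$. The group $A_0=\pi_0(Z_\phi\cap\check M)$ is a subgroup of $A_\phi$, and it acts trivially on $H_\phi\subset\C[\Lie T_\phi]$. Let $\cB(\check M)^s_N$ be the analogue of $\cB^s_N$ for $\check M$, and let $\mathsf E$ be its homology. It suffices to prove that the representations of Springer type are the constituents of $\Ind_{A_0}^{A_\phi}\mathsf E$, since this set is stable under tensor product with $H_\phi$.

If a torus acts on a projective variety and commutes with an automorphism of finite order, then that automorphism has the same Lefschetz number on the variety and on the fixed locus of the torus. Every component of a complex linear algebraic group contains an element of finite order. By (K2), the Lefschetz numbers occurring below are characters of the total homology.

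The fixed locus of $T_\phi$ on $\cB^s_N$ is a disjoint union of copies of $\cB(\check M)^s_N$. So the restriction of $H_*(\cB^s_N)$ to $A_0$ is a multiple of $\mathsf E$. This gives one inclusion.

For the other, let $Y\subset\cB^s_N$ and $Y_0\subset\cB(\check M)^s_N$ be the fixed loci of $h$. They are the varieties attached to $s_0h(c)$ for generic $c$, so (K2) applies to them. Thus $H_*(Y)\cong H_*(\cB^s_N)$ as representations of $A_\phi$, and $H_*(Y_0)\cong\mathsf E$ as representations of $A_0$.

Let $\check P$ be the parabolic subgroup with Levi factor $\check M$ defined by a generic cocharacter of $T_\phi$, and consider the projection $Y\to\Gc/\check P$. For $P$ in its image, the line $\det\n_P\subset\bigwedge\Lie\Gc$ is stable under $h$ and killed by $N$. The weight of $h$ on this line is locally constant. It is zero exactly when $P$ contains $\phi(\SL_2)$. Hence the preimage of the fixed locus $(\Gc/\check P)^\phi$ is open and closed in $Y$.

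The image of $\phi$ acts semisimply on $\Lie\Gc$, so the tangent spaces of $(\Gc/\check P)^\phi$ are quotients of $\Lie Z_\phi$. Therefore the $Z_\phi$-orbits in this fixed locus are open and closed. The preimage of the orbit of $\check P$ is $Z_\phi\times^{Z_\phi\cap\check P}Y_0$. The group $Z_\phi\cap\check P$ is an extension of $A_0$ by a Borel subgroup of $Z_\phi^0$. By parity, the homology of this open and closed part of $Y$ contains $\Ind_{A_0}^{A_\phi}\mathsf E$.
\end{proof}

\end{document}
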